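\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\acc}{q_{\mathrm{acc}}}
\newcommand{\start}{q_{\mathrm{start}}}
\newcommand{\problembox}[4]{\par\medskip\noindent\fbox{\begin{minipage}{.96\linewidth}
\textsc{#1}\hfill Parameter: #2\\ \emph{Input:} #3\\ \emph{Task:} #4\end{minipage}}\par\medskip}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1}}

\title{SETH Implies the $k$-Cycle Hypothesis, and Tight Lower Bounds for\\ Reachability Oracles and Dynamic Parameterized Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

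\begin{abstract}
Some parameterized problems with linear-time algorithms, such as {\sc Directed $k$-Path} and {\sc Directed Feedback Vertex Set}, have no known fast dynamic algorithms.
Alman, Mnich and Vassilevska Williams explained this by a hypothesis on reachability oracles.

We show that the Strong Exponential Time Hypothesis (SETH) implies their hypothesis, with the best possible exponents: no reachability oracle for $m$-edge acyclic graphs has both $O(m^{2-\eps})$ preprocessing time and $O(m^{1-\eps})$ query time.
More generally, SETH implies the $k$-Cycle Hypothesis, which says that for every $\eps>0$ there is a $k$ for which $k$-cycles cannot be detected in $O(m^{2-\eps})$ time.

It follows that on sparse graphs, recomputing from scratch after each update is essentially optimal for the two problems above, for {\sc Steiner Tree} and {\sc Vertex Cover Above LP}, and for $s$-$t$ reachability, strong connectivity and bipartite perfect matching.
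This holds for amortized randomized algorithms with any polynomial preprocessing time.
Most of these bounds need only the hardness of satisfiability for exponential-size nondeterministic branching programs.
\end{abstract}

\section{Introduction}
A dynamic algorithm keeps an instance in memory while it is edited, and answers questions about the current version.
Its baseline is to rerun a static algorithm after every edit.
For a parameterized graph problem that is solvable in $f(k)m^{1+o(1)}$ time, the baseline is almost linear, and one wants to know how far below it one can go.

Alman, Mnich and Vassilevska Williams~\cite{AMV} began the systematic study of this question.
They obtained polylogarithmic update times for {\sc $k$-Path} and {\sc Feedback Vertex Set} in undirected graphs.
They traced the difficulty of the directed versions, and of two further problems, to a single static task.
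A \emph{reachability oracle} preprocesses a directed acyclic graph (DAG) and then tells, for any queried vertices $u,v$, whether $u$ reaches $v$.
Their RO Hypothesis says that no oracle has both $m^{1+o(1)}$ preprocessing time and $m^{o(1)}$ query time.
Their LRO Hypothesis says the same for DAGs with a constant number of layers.
These assumptions give lower bounds of $m^\delta$ per operation, for some $\delta>0$.

The textbook oracles either spend $O(m^2)$ time on the transitive closure or spend $O(m)$ time on each query.
The authors of~\cite{AMV} remark that these two might be optimal, but decline to conjecture it.
Later work assumed a closely related statement, the \emph{$k$-Cycle Hypothesis}~\cite{AHRVW}: for every $\eps>0$ there is a $k$ such that directed $k$-cycles cannot be detected in $O(m^{2-\eps})$ time.
It has since served as a separate foundation for lower bounds in sparse graphs.
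To our knowledge, none of these three hypotheses was known to follow from the Strong Exponential Time Hypothesis (SETH).

This leaves three questions:
\begin{itemize}
\item Does the hardness of reachability oracles follow from the hardness of satisfiability?
\item Does the $k$-Cycle Hypothesis follow from it?
\item Is recomputation from scratch optimal for the hard dynamic problems of~\cite{AMV}?
\end{itemize}
Assuming SETH, we answer all three affirmatively.

\subsection{Prior Work}
Directed $k$-cycles can be detected in $O(m^{2-1/\lceil k/2\rceil})$ time~\cite{AYZ97}.
Fast matrix multiplication improves this~\cite{YZ04,DVV19}, but the exponent still tends to $2$ as $k$ grows.

The closest lower bounds are due to Lincoln, Vassilevska Williams and Williams~\cite{LVW}; see also~\cite{LV20}.
They reduce clique problems to cycle problems.
This gives exponents approaching $2$ for \emph{combinatorial} algorithms, and for minimum-weight cycles under a hypothesis on weighted cliques.
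For unweighted cycles and arbitrary algorithms, they start from constraints of arity $h$ and obtain exponents below $h/(h-1)$.
Thus {\sc Max-3-SAT} and $3$-uniform hypercliques give exponents below $3/2$.
SETH requires $h$ to grow, so this route gives no superlinear bound under SETH.

For dynamic problems, Abboud and Vassilevska Williams~\cite{AV14} derived $m^{1-o(1)}$ lower bounds from SETH for counting-type questions, such as the number of vertices reachable from a source.
For $s$-$t$ reachability, strong connectivity and matching they used other conjectures.
The OMv conjecture gives $m^{1/2-o(1)}$ per operation for $s$-$t$ reachability~\cite{HKNS}.
The LRO Hypothesis was derived in~\cite{AMV} from the Triangle Conjecture and from the 3SUM Conjecture.
The latter gives $m^{4/3-o(1)}$ preprocessing time or $m^{1/3-o(1)}$ query time.

Section~\ref{sec:related} discusses the origins of our techniques and further related results.

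\subsection{Our Contributions}
We use two assumptions, both stated in Section~\ref{sec:formal}.
One is SETH.
The other, BP-SETH, makes the same claim about nondeterministic branching programs of size $2^{\sigma N}$ on $N$ variables, where $\sigma>0$ is arbitrarily small.
SETH implies BP-SETH, so every bound under BP-SETH also holds under SETH.

\heading{Hardness Results.}
Our main result concerns short cycles.

\begin{theorem}\label{thm:cycle}
Let $\eps>0$.
Assuming SETH, there is a constant $k$ such that $k$-cycles in $m$-edge graphs cannot be detected in $O(m^{2-\eps})$ time.
This holds for directed and for undirected graphs.
Assuming BP-SETH, the girth of an unweighted directed graph cannot be approximated within a factor smaller than $2$ in $O(m^{2-\eps})$ time.
\end{theorem}

The same construction shows that the textbook oracles are optimal.

\begin{theorem}\label{thm:oracle}
Let $\eps>0$.
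Assuming BP-SETH, no reachability oracle for $m$-edge DAGs has $O(m^{2-\eps})$ preprocessing time and $O(m^{1-\eps})$ query time.
Assuming SETH, this holds already for layered DAGs of some constant depth.
In particular, BP-SETH implies the RO Hypothesis, and SETH implies the LRO Hypothesis.
\end{theorem}

For dynamic problems we can allow any polynomial preprocessing time.

\begin{theorem}\label{thm:dynamic}
Let $\eps>0$, let $c$ be a constant, and let $f$ be any function.
Consider graphs with $n$ vertices and $O(n)$ edges under edge insertions and deletions.
None of the following problems has a dynamic algorithm with $O(f(k)n^c)$ preprocessing time and $O(f(k)n^{1-\eps})$ amortized time per update and query:
\begin{itemize}
\item assuming SETH, {\sc Directed $k$-Path}, and {\sc Steiner Tree} with two terminals that can be activated and deactivated;
\item assuming BP-SETH, {\sc Directed Feedback Vertex Set} and {\sc Vertex Cover Above LP}, both already for $k=0$;
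\item assuming BP-SETH, the unparameterized problems $s$-$t$ reachability, strong connectivity, bipartite perfect matching, and $s$-$t$ distance in undirected unweighted graphs.
\end{itemize}
If the graph of {\sc Steiner Tree} is fixed and only the terminals change, the bound holds for algorithms with $O(f(k)n^{2-\eps})$ preprocessing time.
\end{theorem}

\heading{Discussion of the Results.}
All the exponents are optimal.
A search from every vertex computes the directed girth and the transitive closure in $O(m^2)$ time, and $k$-cycles can be found within the same bound for fixed $k$.
Every problem in Theorem~\ref{thm:dynamic} can be solved from scratch in $f(k)(n+m)^{1+o(1)}$ time (see Section~\ref{sec:related}).
The restriction on preprocessing in the last sentence of that theorem is also necessary, since a table of all distances answers two-terminal queries at once.

By Theorem~\ref{thm:cycle}, every lower bound proved from the $k$-Cycle Hypothesis now holds under SETH.
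Examples are the bounds for dynamic diameter~\cite{AHRVW}, for approximating the girth~\cite{DV20}, and for incremental and decremental shortest paths~\cite{PVW20}.
Our reduction also raises the exponent obtained from {\sc Max-3-SAT} and from hypercliques from $3/2$ to $2$ (Proposition~\ref{prop:other}).

The hypotheses of~\cite{AMV} need much less than SETH.
If the LRO Hypothesis fails, then for every $h$ and every $\delta>0$, satisfiability of $h$-CNF formulas can be decided in $O(2^{(1/2+\delta)N})$ time (Section~\ref{sec:oracles}).

Our results have two limits.
They concern time, and say nothing about the space of an oracle.
Also, the number of layers obtained from SETH is a large constant, so we do not derive the Triangle Conjecture.

\heading{Preliminaries.}
We write $[R]=\{0,\ldots,R-1\}$, and we work on the word-RAM.
A \emph{layered DAG of depth $K$} has a partition of its vertices into layers $0,\ldots,K$, with every arc going from some layer to the next.
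We add isolated vertices where convenient, so our hard instances have $m=O(n)$.

Algorithms may be randomized, with error probability at most $1/3$ per answer.
Our reductions are deterministic, and ask $2^{O(N)}$ queries that do not depend on earlier answers.
A majority vote among $O(N)$ independent copies therefore makes all answers correct with probability at least $2/3$.
The exponents below leave room for this extra factor, and we do not mention it again.

\section{Overview of the Techniques}
Given a formula on $N$ variables, we want a graph with about $2^{N/2}$ edges that has a short cycle exactly when the formula is satisfiable.
The name of a vertex then has room for only half of an assignment.

The reductions of~\cite{LVW} store a window of the variables in each layer, and slide the window around the cycle.
A variable must stay in the window for one contiguous stretch, since otherwise its values in different stretches need not agree.
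To check every clause of width $h$, the window must then hold about a $1-1/h$ fraction of the variables.

\heading{Storing two blocks in one.}
Split the variables into $2g$ blocks, and read them as integers $x_1,y_1,\ldots,x_g,y_g\in[R]$, where $R\approx2^{N/(2g)}$.
A vertex stores one integer $p_j$ for each \emph{pair} $(x_j,y_j)$.
Initially $p_j=x_j$.
Whenever the pair is needed, the path guesses $y_j$ and adds the guess to $p_j$.
After $c$ correct guesses we have $p_j=x_j+cy_j$.
The next guess therefore reveals the other block too, as $x_j=p_j-cy_j$.

So a single edge can see any $h$ pairs, at the price of out-degree $R^h$, and it can check all clauses on those pairs.
There are only $\binom gh$ sets of $h$ pairs.
Each $p_j$ therefore grows by at most a constant factor, and there are $O(R^g)=O(2^{N/2})$ vectors $p$.

\heading{Catching false guesses.}
Nothing so far makes the guesses $a_1,\ldots,a_c$ for $y_j$ agree.
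At the end, the path makes one more guess $b$ and subtracts $cb$ from $p_j$.
If the path is to close into a cycle, $p_j$ must return to $x_j$, so $b$ is the average of the earlier guesses.
Then $\sum_i a_i^2\ge cb^2$, with equality only if all guesses agree.
The difference is nonnegative for every $j$, so one counter of range $O(R^2)$ tests equality for all $j$ together.

The graph has $O(R^{g+h+2})$ edges, while there are $R^{2g}$ assignments.
The ratio of the exponents tends to $2$ as $g$ grows.
The path may read each pair many times and may carry a small state, so the same graph can simulate a branching program.

\section{Related work}\label{sec:related}
Using strict convexity to force equal summands goes back to Behrend~\cite{Behrend}.
Graphs built from the equation $a_1+\cdots+a_c=cb$ are used in property testing~\cite{Alon02}.
Convexity also yields the layered graphs with unique paths of Hesse~\cite{Hesse}.
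Kosowski, Uzna\'nski and Viennot~\cite{KUV} keep such graphs sparse by moving one coordinate at a time and charging the square of each step, and our graph resembles theirs.
Abboud, Bringmann, Hermelin and Shabtay~\cite{ABHS} used Behrend's sets to make copies of a variable agree, in their reduction from SETH to {\sc Subset Sum}.
Our addition to these ideas is to place the other half of the assignment in the starting point, and to decode both halves from the position and the step.
This is what gains the factor $2$ in the exponent.

Branching programs were introduced as a source of fine-grained hardness by Abboud, Hansen, Vassilevska Williams and Williams~\cite{AHVW}.
They also explain how faster satisfiability algorithms for such programs lead to new circuit lower bounds.
The space needed by reachability oracles is a separate question, studied in~\cite{Patrascu,GKLP}.
Majewski and Pilipczuk~\cite{MP26} recently gave a SETH-based lower bound for dynamic degeneracy.
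For reachability in planar and minor-free digraphs, sublinear update time is possible; see~\cite{KW26}.

The static algorithms that match Theorem~\ref{thm:dynamic} are color-coding for {\sc Directed $k$-Path}~\cite{AYZ95}, and the algorithms of~\cite{EMV} for {\sc Steiner Tree} and of~\cite{LRS} for {\sc Directed Feedback Vertex Set}.
Bipartite matching takes almost linear time~\cite{CKL}, and together with~\cite{IOY} this covers {\sc Vertex Cover Above LP}.
The remaining problems are solved by graph search.

\section{Hypotheses and Programs -- Formalizations}\label{sec:formal}

\heading{Satisfiability.}
The first hypothesis is from Impagliazzo and Paturi~\cite{IP}.

\begin{hypothesis}[SETH]
For every $\delta>0$ there is an $h$ such that satisfiability of $h$-CNF formulas on $N$ variables cannot be decided in $O(2^{(1-\delta)N})$ time.
\end{hypothesis}

A \emph{nondeterministic branching program} is an acyclic directed multigraph with a start node and an accepting node.
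Each arc is labeled by a literal or by the constant $1$.
An assignment satisfies the program if all labels are true on some path from the start node to the accepting node.
The \emph{size} is the number of nodes plus the number of arcs.

\begin{hypothesis}[BP-SETH]
There are no constants $\sigma,\delta>0$ such that satisfiability of nondeterministic branching programs with $N$ variables and size at most $2^{\sigma N}$ can be decided in $O(2^{(1-\delta)N})$ time.
\end{hypothesis}

This is a variant of the hypothesis in~\cite{AHVW} that allows larger programs.
Every De Morgan formula, and so every CNF formula, has an equivalent program of linear size.
Hence SETH implies BP-SETH.

\heading{Oracles.}
We use the hypotheses of~\cite{AMV} in the following form.

\begin{hypothesis}[RO and LRO]
The RO Hypothesis states that for some $\eps>0$, no reachability oracle for $m$-edge DAGs has $O(m^{1+\eps})$ preprocessing time and $O(m^\eps)$ query time.
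The LRO Hypothesis states this for layered DAGs of some constant depth, with queries from the first layer to the last.
\end{hypothesis}

\heading{Block programs.}
One intermediate model covers all the problems we reduce from.
For a vector $x$ and an index set $J$, let $x_J$ be the restriction of $x$ to $J$.

\begin{definition}
Let $g,R,T,W,h$ be positive integers with $h\le g$.
A \emph{block program} with these parameters has a set $Q$ of at most $W$ states, two of which are marked $\start$ and $\acc$ (they may coincide).
For each step $\tau=1,\ldots,T$ it has a set $J_\tau\subseteq\{1,\ldots,g\}$ with $|J_\tau|\le h$, and an explicitly given table
\[
\Gamma_\tau\subseteq Q\times[R]^{J_\tau}\times[R]^{J_\tau}\times Q .
\]
It \emph{accepts} $(x,y)\in[R]^g\times[R]^g$ if there are states $q_0=\start,q_1,\ldots,q_T=\acc$ such that $(q_{\tau-1},x_{J_\tau},y_{J_\tau},q_\tau)\in\Gamma_\tau$ for every $\tau$.
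\end{definition}

\section{Pair Reachability}\label{sec:pair}
All our lower bounds pass through the following problem.

\problembox{Pair Reachability}{$K$}{A layered DAG of depth $K$ with first layer $s_1,\ldots,s_r$ and last layer $t_1,\ldots,t_r$.}{Decide whether $s_i$ reaches $t_i$ for some $i$.}

An instance has \emph{size at most $M$} if it has at most $M$ vertices and at most $M$ arcs.

\subsection{From block programs to graphs}

\begin{lemma}\label{lem:main}
Let $P$ be a block program with parameters $g,R,T,W,h$.
Put
\[
K=T+g\qquad\text{and}\qquad M=(K+1)\,hT\,(T+1)^g\,W^2R^{g+h+2}.
\]
In $M\log^{O(1)}M$ time one can construct a layered DAG of depth $K$ and size at most $M$, with first layer $\{s_x\}_{x\in[R]^g}$ and last layer $\{t_x\}_{x\in[R]^g}$, such that $s_x$ reaches $t_x$ if and only if $P$ accepts $(x,y)$ for some $y\in[R]^g$.
\end{lemma}

\begin{proof}
Let $c_j(\tau)$ be the number of sets among $J_1,\ldots,J_\tau$ that contain $j$, and let $c_j=c_j(T)$.
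Then $c_j\le T$ and $\sum_jc_j\le hT$.

\heading{Vertices.}
For $0<i<K$, layer $i$ consists of all tuples $(i,p,q,e)$ with a \emph{position} $p\in[(T+1)R]^g$, a state $q\in Q$, and a \emph{counter} $e\in[hTR^2]$.
The first and last layers consist of the vertices
\[
s_x=(0,x,\start,0)\qquad\text{and}\qquad t_x=(K,x,\acc,0),\qquad x\in[R]^g .
\]

\heading{Arcs.}
There are two kinds of arcs.
In both cases, an arc is included only if its head is one of the vertices just defined.
\begin{itemize}
\item \emph{Reading arcs.}
Let $1\le\tau\le T$, and let $(\tau-1,p,q,e)$ be a vertex.
For each \emph{guess} $a\in[R]^{J_\tau}$, define $\xi$ by
\begin{equation}\label{eq:decode}
\xi_j=p_j-c_j(\tau-1)\,a_j\qquad(j\in J_\tau).
\end{equation}
For each $q'$ with $(q,\xi,a,q')\in\Gamma_\tau$, add an arc to
\[
\Bigl(\tau,\;p+a,\;q',\;e+\sum_{j\in J_\tau}a_j^2\Bigr),
\]
where $a$ is extended by zeros outside $J_\tau$.
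If $\xi\notin[R]^{J_\tau}$, the guess produces no arc.

\item \emph{Returning arcs.}
Let $1\le j\le g$, and let $(T+j-1,p,q,e)$ be a vertex.
For each guess $b\in[R]$, add an arc to
\[
\bigl(T+j,\;p-c_jb\,\mathbf 1_j,\;q,\;e-c_jb^2\bigr),
\]
where $\mathbf 1_j$ is the $j$th unit vector.
\end{itemize}

\heading{Size.}
Each layer has at most $((T+1)R)^g\cdot W\cdot hTR^2$ vertices, and each vertex has at most $WR^h$ candidate arcs.
Hence the size is at most $M$.
The tables have at most $TW^2R^{2h}\le M$ entries, and $g\le\log_2M$.
So we can test every candidate arc within the stated time.

\heading{An accepted input gives a path.}
Suppose that $P$ accepts $(x,y)$ through states $q_0,\ldots,q_T$.
Start at $s_x$, and in step $\tau$ use the guess $y_{J_\tau}$ and the state $q_\tau$.
By induction, in layer $\tau\le T$ the position and the counter are
\[
p_j=x_j+c_j(\tau)y_j<(T+1)R,\qquad e=\sum_jc_j(\tau)y_j^2<hTR^2 .
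\]
Indeed, if this holds in layer $\tau-1$, then~\eqref{eq:decode} gives $\xi=x_{J_\tau}$, so the required arc exists.

Next use the guess $y_j$ on the $j$th returning arc.
This resets $p_j$ to $x_j$ and removes the term $c_jy_j^2$ from the counter.
Both stay in range, and the path ends at $t_x$.

\heading{A path gives an accepted input.}
Take any path from $s_x$ to $t_x$.
Let $a^\tau\in[R]^{J_\tau}$ be a guess that produces its $\tau$th reading arc, and let $b_j$ be a guess that produces its $j$th returning arc.
The path starts and ends at position $x$, so
\begin{equation}\label{eq:sum}
\sum_{\tau:\,j\in J_\tau}a^\tau_j=c_jb_j\qquad\text{for every }j .
\end{equation}
It starts and ends with counter $0$, so
\begin{equation}\label{eq:squares}
\sum_j\sum_{\tau:\,j\in J_\tau}(a^\tau_j)^2=\sum_jc_jb_j^2 .
\end{equation}
Expanding the squares and applying~\eqref{eq:sum} and~\eqref{eq:squares} gives
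\[
\sum_j\sum_{\tau:\,j\in J_\tau}(a^\tau_j-b_j)^2
=\sum_jc_jb_j^2-2\sum_jb_j\cdot c_jb_j+\sum_jc_jb_j^2=0 .
\]
Hence $a^\tau_j=b_j$ whenever $j\in J_\tau$.

Put $y=(b_1,\ldots,b_g)$.
For $1\le\tau\le T$, the position in layer $\tau-1$ is then $p_j=x_j+c_j(\tau-1)y_j$, so~\eqref{eq:decode} gives $\xi=x_{J_\tau}$.
The states $q_0,\ldots,q_T$ on the path therefore satisfy $(q_{\tau-1},x_{J_\tau},y_{J_\tau},q_\tau)\in\Gamma_\tau$ for every $\tau$.
We have $q_0=\start$.
Returning arcs preserve the state, so $q_T=\acc$.
Thus $P$ accepts $(x,y)$.
\end{proof}

\subsection{From satisfiability to block programs}

\begin{lemma}\label{lem:sat}
Let $0<\eta\le1$.
In each of the following cases, an input on $N$ variables can be turned in $O(2^{(1+\eta)N/2})$ time into a {\sc Pair Reachability} instance of size $O(2^{(1+\eta)N/2})$ that is positive exactly when the input is satisfiable.
\begin{enumerate}
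\item[(a)] The input is an $h$-CNF formula, for a constant $h$.
The depth then depends only on $h$ and $\eta$.
\item[(b)] The input is a nondeterministic branching program of size at most $2^{\sigma N}$, for a suitable $\sigma=\sigma(\eta)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $g$ will be a constant.
Add unused variables, and split the variables into $2g$ blocks of $\lceil N/(2g)\rceil$ variables each.
With $R=2^{\lceil N/(2g)\rceil}$, assignments correspond to pairs $(x,y)\in[R]^g\times[R]^g$.
A variable \emph{has index $j$} if it lies in the block $x_j$ or in the block $y_j$.

(a) Let $g=\lceil2(h+2)/\eta\rceil$.
The block program has one state, and one step for each set $J$ of $h$ indices, so $T=\binom gh$.
The table for $J$ allows those values of $(x_J,y_J)$ that satisfy every clause whose variables all have indices in $J$.
Every clause is checked in some step, so the program accepts exactly the satisfying assignments.
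Lemma~\ref{lem:main} gives constant depth and
\[
M=O(R^{g+h+2})=O\bigl(2^{(1+(h+2)/g)N/2}\bigr)=O\bigl(2^{(1+\eta/2)N/2}\bigr).
\]

(b) Let $g=\lceil12/\eta\rceil$, let $\sigma=\eta/(8(g+4))$, and let $S\le2^{\sigma N}$ be the size of the branching program.
The states of the block program are the nodes of the branching program.
There are $S$ rounds of $g$ steps, and the $j$th step of each round reads the set $\{j\}$.
In this step the program may stay in its state, follow an arc labeled $1$, or follow an arc labeled by a true literal whose variable has index $j$.

An accepting run traces a path with true labels.
Conversely, such a path has fewer than $S$ arcs, and the program can follow one of them in each round.
So the program accepts exactly the satisfying assignments.
Here $T=gS$, $W\le S$ and $h=1$, and Lemma~\ref{lem:main} gives
\[
M=O(S^{g+4}R^{g+3})=O\bigl(2^{\eta N/8}\cdot2^{(1+\eta/4)N/2}\bigr)=O\bigl(2^{(1+\eta/2)N/2}\bigr).
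\]

In both cases the tables and the graph can be built in $M\cdot N^{O(1)}$ time, which is within the claimed bound.
\end{proof}

Applying Lemma~\ref{lem:sat} with $\eta$ slightly below $\delta$ gives the following.

\begin{corollary}\label{cor:transfer}
Let $1\le\alpha\le2$ and $0<\delta\le1$.
\begin{enumerate}
\item[(a)] If for every constant depth, {\sc Pair Reachability} instances of size $M$ can be solved in $O(M^\alpha)$ time, then for every $h$, satisfiability of $h$-CNF formulas can be decided in $O(2^{(\alpha/2+\delta)N})$ time.
\item[(b)] If one algorithm achieves $O(M^\alpha)$ time for all depths, then for some $\sigma>0$ the same running time is possible for nondeterministic branching programs of size at most $2^{\sigma N}$.
\end{enumerate}
For $\alpha<2$ and $\delta=(2-\alpha)/4$, conclusion (a) contradicts SETH and conclusion (b) contradicts BP-SETH.
\end{corollary}

\section{Conditional Lower Bounds}
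Throughout this section we assume, without loss of generality, that $\eps\le1$.

\subsection{$k$-Cycle and Girth}
\problembox{$k$-Cycle}{$k$}{A directed or undirected graph $G$ with $m$ edges.}{Decide whether $G$ has a cycle on exactly $k$ vertices.}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Take a {\sc Pair Reachability} instance of depth $K$.
By subdividing all arcs into the last layer at most twice, we may assume that $K$ is odd and $K\ge3$.
Form a directed graph $G$ by identifying $s_i$ with $t_i$ for every $i$.

Every arc of $G$ increases the layer number by $1$ modulo $K$.
So the length of every directed cycle is a multiple of $K$.
A directed cycle of length $K$ meets each layer once, and is the same as a path from some $s_i$ to $t_i$.
The girth of $G$ is therefore $K$ if the instance is positive, and at least $2K$ otherwise.

Now take a cycle of length $K$ in the undirected version of $G$.
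Each of its edges changes the layer number by $+1$ or $-1$.
The sum of these changes is odd, is divisible by $K$, and has absolute value at most $K$.
So the sum is $\pm K$, and the cycle is a directed cycle of $G$.

Thus $O(m^{2-\eps})$-time algorithms for {\sc $k$-Cycle} for all $k$, directed or undirected, would give the premise of Corollary~\ref{cor:transfer}(a) with $\alpha=2-\eps$.
An algorithm that approximates the directed girth within a factor below $2$ in that time would give the premise of Corollary~\ref{cor:transfer}(b).
\end{proof}

The two problems behind the exponent $3/2$ in~\cite{LVW} also fit into block programs.

\begin{proposition}\label{prop:other}
\leavevmode
\begin{enumerate}
\item[(a)] If directed {\sc $k$-Cycle} can be solved in $O(m^{2-\eps})$ time for every $k$, then for every $h$, {\sc Max-$h$-SAT} with polynomially many clauses can be solved in $O(2^{(1-\eps/5)N})$ time.
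\item[(b)] Let $g\ge3$, $k=\binom g3+g$ and $\alpha\ge1$.
If directed {\sc $k$-Cycle} can be solved in $O(m^\alpha)$ time, then a clique on $2g$ vertices in an $R$-vertex $3$-uniform hypergraph can be detected in $R^{\alpha(g+5)}\log^{O(1)}R$ time.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) In the proof of Lemma~\ref{lem:sat}(a), assign each clause to one step that reads all its variables.
Let the state count the satisfied clauses, and add a last step that enters $\acc$ if the count reaches a given target.
This multiplies $M$ by $N^{O(1)}$, so the bounds of that lemma are unchanged.
Take $\eta=\eps/4$, for which $(1+\eta)(1-\eps/2)\le1-\eps/4$, and try every target.

(b) Let $x$ and $y$ together list $2g$ vertices of the hypergraph.
Use one state, and one step for each set $J$ of three indices.
This step checks that every three of the six entries of $(x_J,y_J)$ form a hyperedge.
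The program accepts exactly the lists that form a clique.
Lemma~\ref{lem:main} gives depth $k$ and size $O(R^{g+5})$.
Identify $s_x$ with $t_x$ as above.
\end{proof}

So if these cliques require $R^{2g-o(1)}$ time, then $\alpha\ge2g/(g+5)=2-O(k^{-1/3})$.

\subsection{Reachability Oracles}\label{sec:oracles}
\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Suppose that an oracle has $O(m^\alpha)$ preprocessing time and $O(m^{\alpha-1})$ query time, where $1\le\alpha<2$.
Given a {\sc Pair Reachability} instance of size $M$, preprocess its DAG and query the at most $M$ pairs $(s_i,t_i)$.
This takes $O(M^\alpha)$ time.

By Corollary~\ref{cor:transfer}, one such oracle for all DAGs contradicts BP-SETH, and such oracles for all constant depths contradict SETH.
Taking $\alpha=2-\eps$ proves the lower bounds, and taking $\alpha=3/2$ gives the RO and LRO Hypotheses.
\end{proof}

If the LRO Hypothesis fails, the same argument applies with $\alpha$ arbitrarily close to $1$.
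Corollary~\ref{cor:transfer}(a) then gives the running time $O(2^{(1/2+\delta)N})$ announced in the introduction.

\subsection{Dynamic Problems with Polynomial Preprocessing}
To allow polynomial preprocessing, we run many small instances through one data structure.
We first isolate what we need from a dynamic problem.

\begin{definition}
A dynamic graph problem \emph{encodes layered reachability} if for all $M$ and $K$ there is a base instance $G_0$ with the following properties.
\begin{itemize}
\item $G_0$ has $n=\Theta(M)$ vertices and $O(n)$ edges, and can be built in $O(n)$ time.
Its parameter and the hidden constants depend only on $K$.
\item Every layered DAG $D$ of depth $K$ on the vertex set $[M]$ has an instance $G(D)$, obtained from $G_0$ by inserting, for each arc of $D$, one edge that can be computed in constant time.
\item Given $u$ in the first layer of $D$ and $v$ in the last, $O(1)$ updates to $G(D)$ and one query decide whether $u$ reaches $v$.
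Another $O(1)$ updates restore $G(D)$.
\end{itemize}
The encoding is \emph{uniform} if the parameter and the constants do not depend on $K$.
\end{definition}

\begin{lemma}\label{lem:dynamic}
Suppose that a problem encodes layered reachability, and that on graphs with $O(n)$ edges it has an algorithm with $O(f(k)n^c)$ preprocessing time and $O(f(k)n^{1-\eps})$ amortized time per operation.
Then SETH fails.
If the encoding is uniform, then BP-SETH fails.
\end{lemma}

\begin{proof}
We may assume $c\ge1$.
Put $\eta=\eps/4$.
Given an $h$-CNF formula on $N$ variables, leave $N'=\lfloor N/(2c)\rfloor$ variables free, and go through all $2^{N-N'}$ assignments to the others.
Lemma~\ref{lem:sat}(a) turns each restricted formula into a {\sc Pair Reachability} instance.
All these instances have the same constant depth and, after padding, the same vertex set $[M]$, where $M=\Theta(2^{(1+\eta)N'/2})$.
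In particular, $f(k)$ is a constant.

Preprocess $G_0$ once.
This takes $O(M^c)=O(2^{N/2})$ time.
For each instance $D$ in turn, insert the edges of $G(D)$, test all pairs $(s_i,t_i)$, and delete the edges again.
The formula is satisfiable exactly when some test succeeds.

Each instance takes $O(M)$ time to build and uses $O(M)$ operations.
The graph has $O(n)$ edges at all times.
Since $(1+\eta)(1-\eps/2)\le1-\eps/4$, the total time after preprocessing is
\[
O\bigl(2^{N-N'}M^{2-\eps}\bigr)=O\bigl(2^{N-\eps N'/4}\bigr)=O\bigl(2^{(1-\eps/(8c))N}\bigr).
\]
The saving in the exponent does not depend on $h$, so SETH fails.

If the encoding is uniform, start from a branching program of size at most $2^{\sigma(\eta)N/(3c)}$.
Fixing variables does not increase the size, and this size is at most $2^{\sigma(\eta)N'}$ for large $N$.
So Lemma~\ref{lem:sat}(b) applies to each restriction.
The depth is no longer constant, but by uniformity the calculation is unchanged.
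\end{proof}

The sequence of operations in this proof does not depend on the answers.
The lower bounds therefore hold even for algorithms that see the whole sequence in advance.

It remains to give the encodings.
They follow~\cite{AMV,AV14}, except that the gadget for {\sc Vertex Cover Above LP} is changed so that a yes/no answer suffices.
Below, $D$ is a layered DAG of depth $K$, the vertex $u$ lies in its first layer, and $v$ lies in its last layer.

\subsection{Directed $k$-Path}
\problembox{Directed $k$-Path}{$k$}{A directed graph $G$.}{Decide whether $G$ has a directed path with $k$ vertices.}

Let $G(D)$ be $D$ with two new vertices $s$ and $t$, and let $k=K+3$.
To test $(u,v)$, insert the arcs $(s,u)$ and $(v,t)$.
A path with $K+3$ vertices must use $s$, one vertex from each layer, and $t$.
It exists exactly when $u$ reaches $v$.

\subsection{Steiner Tree}
\problembox{Steiner Tree}{$k$}{A connected undirected graph $G$ and a set of active terminals.}{Decide whether some tree in $G$ with at most $k$ edges contains all active terminals.}

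Let $k=K$.
Forget the directions in $D$.
To make the graph connected, join a new vertex $z$ to each vertex of $D$ by its own path with $K$ edges.
To test $(u,v)$, activate $u$ and $v$.

A path from $u$ to $v$ that uses a new vertex passes through $z$, and has at least $2K$ edges.
Any other path from $u$ to $v$ with at most $K$ edges must advance one layer with every edge.
So a tree with at most $k$ edges exists exactly when $u$ reaches $v$ in $D$.

These tests change no edges.
Hence an algorithm for a fixed graph is a reachability oracle for depth $K$, and Theorem~\ref{thm:oracle} gives the last sentence of Theorem~\ref{thm:dynamic}.

\subsection{Directed Feedback Vertex Set}
\problembox{Directed Feedback Vertex Set}{$k$}{A directed graph $G$.}{Decide whether deleting at most $k$ vertices makes $G$ acyclic.}

Let $G(D)=D$ and $k=0$.
To test $(u,v)$, insert the arc $(v,u)$.
This creates a cycle exactly when $u$ reaches $v$.
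The encoding is uniform.

\subsection{Vertex Cover Above LP}
\problembox{Vertex Cover Above LP}{$k$}{An undirected graph $G$, whose minimum fractional vertex cover has value $\mathrm{LP}(G)$.}{Decide whether $G$ has a vertex cover of size at most $\mathrm{LP}(G)+k$.}

Let $k=0$.
For each $w\in V(D)\cup\{a,b\}$, where $a$ and $b$ are new, take two adjacent vertices $w^+$ and $w^-$.
For each arc $(w,z)$ of $D$, add the edge $\{w^-,z^+\}$.
To test $(u,v)$, join $u^+$ to both $a^+$ and $a^-$, and join $v^-$ to both $b^+$ and $b^-$.

The pairs $\{w^+,w^-\}$ form a perfect matching, so $\mathrm{LP}(G)$ equals the number of pairs.
A vertex cover $C$ of that size contains exactly one vertex from each pair.
It therefore contains $u^+$ and $v^-$.
The set $X=\{w\in V(D):w^+\in C\}$ then contains $u$ but not $v$.
If $w\in X$ and $(w,z)$ is an arc, then $w^-\notin C$, so $z\in X$.
Hence $u$ does not reach $v$.

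Conversely, suppose that the set $X$ of vertices reachable from $u$ does not contain $v$.
Then
\[
\{w^+:w\in X\}\cup\{w^-:w\in V(D)\setminus X\}\cup\{a^+,b^+\}
\]
is a vertex cover of size $\mathrm{LP}(G)$.
The encoding is uniform.

\subsection{Reachability, Strong Connectivity, Distance and Matching}
For \emph{$s$-$t$ reachability}, add vertices $s$ and $t$ to $D$, and test $(u,v)$ by inserting $(s,u)$ and $(v,t)$.

For \emph{strong connectivity}, also add permanent arcs from every other vertex to $s$, and from $t$ to every other vertex.
The graph is strongly connected exactly when $s$ reaches $t$.
A simple path from $s$ to $t$ uses no permanent arc, so this happens exactly when $u$ reaches $v$ in $D$.

For \emph{$s$-$t$ distance}, forget the directions in the encoding of $s$-$t$ reachability.
The distance is $K+2$ if $u$ reaches $v$ in $D$, and is larger otherwise.

For \emph{bipartite perfect matching}, take an edge $\{w^+,w^-\}$ for each vertex $w$ of $D$, an edge $\{w^-,z^+\}$ for each arc $(w,z)$, and two further vertices $s$ and $t$.
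Test $(u,v)$ by inserting $\{s,u^+\}$ and $\{v^-,t\}$.
The matching formed by the edges $\{w^+,w^-\}$ misses only $s$ and $t$.
Its augmenting paths have the form $s,u^+,u^-,\ldots,v^+,v^-,t$, and correspond to the paths from $u$ to $v$ in $D$.
So a perfect matching exists exactly when $u$ reaches $v$.

These four encodings are uniform.
Applying Lemma~\ref{lem:dynamic} to all the encodings above completes the proof of Theorem~\ref{thm:dynamic}.

\section{Conclusion}
The $k$-Cycle Hypothesis and both oracle hypotheses of~\cite{AMV} are consequences of SETH.
Under SETH, the hard dynamic problems of that paper admit no polynomial improvement over recomputation on sparse graphs.
Two questions remain.

First, can the depth be made small?
A superlinear lower bound under SETH for cycles of length three would give the Triangle Conjecture.
Our method needs many layers, because each layer reads only a few blocks.

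Second, does the RO Hypothesis follow from the Exponential Time Hypothesis, or from $\mathsf{FPT}\ne\mathsf{W}[1]$?
Our reduction turns an optimal oracle into a square-root speedup for satisfiability.
Since {\sc Pair Reachability} can be solved in quadratic time, a reduction of the same kind with a smaller graph would itself refute SETH.

\end{document}
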